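# Self-correcting quantum memories with non-Clifford gates in three and four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a local commuting projector Hamiltonian in $\mathbb R^3$ that is a self-correcting quantum memory and has a logical CCZ gate of constant depth. It is a quantum double model for a group of unitriangular matrices, placed on a hierarchy of sheets. Larger matrices give the gate $C^{r-1}Z$ for every $r$. The lowest dimension previously known to allow self-correction together with such a non-Clifford gate was five. Taking an abelian gauge group, we also obtain self-correcting CSS codes in $\mathbb R^4$ with a transversal CCZ gate. This settles a problem of Lin, Wang and Hsieh, and the same construction attains the Pastawski–Yoshida bound in every dimension $D\ge4$.

# Part I. Preliminaries

## 1 Introduction

A self-correcting quantum memory keeps a quantum state in contact with a cold bath, without active error correction, for a time that grows rapidly with its size. The first example was the four-dimensional toric code [DKLP02, AHHH10]. Balasubramanian, Davydova and Lin [BDL26] recently found a self-correcting CSS code in three dimensions, and Yuan [Yua26] brought the parameters of such codes close to optimal. Throughout, dimension means spatial dimension.

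One would also like to compute in such a memory. The safest logical gates are local circuits of constant depth, and a universal computer needs a non-Clifford gate. So one asks for the smallest dimension in which a self-correcting memory has a non-Clifford gate of constant depth.

Bombin, Chhajlany, Horodecki and Martin-Delgado [BCHM13] achieved this in six dimensions. Hsin, Kobayashi and Zhu [HKZ24] reached five with a non-Abelian higher-form gauge theory. In the other direction, Pastawski and Yoshida [PY15] proved that for a local *stabilizer* Hamiltonian in $D$ dimensions with a macroscopic energy barrier, all such gates lie in level $D-1$ of the Clifford hierarchy. Stabilizer codes therefore need $D\ge4$, and Lin, Wang and Hsieh [LWH24, §8] asked whether $D=4$ is attained. The outlook of [BDL26] names the non-Clifford gate as the main obstacle to a passive quantum computer in three dimensions. In two dimensions, non-Abelian quantum doubles do have such gates [KZH26, WS26]. However, two-dimensional commuting projector codes with local topological order have a constant energy barrier [LP13].

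There are two difficulties in three dimensions.

- By [PY15] the model cannot be a stabilizer code. The recursion that produces self-correction must therefore respect a non-Abelian group law, and it must also respect the gate.
- The stability proofs in [BDL26, Yua26] treat $X$ and $Z$ errors separately and use the linearity of the syndrome. Neither feature survives in a non-Abelian model.

In this work we overcome both. A Hamiltonian or circuit is *local in $\mathbb R^D$* if every unit ball contains $O(1)$ qubits and every term or gate has diameter $O(1)$. Self-correction, and what it means to implement a gate, are defined in Section 2. The gate $C^{r-1}Z$ multiplies $|b_1\dots b_r\rangle$ by $(-1)^{b_1\cdots b_r}$. It lies in level $r$ of the Clifford hierarchy and in no lower level.

**Theorem 1.1.** *For every $r\ge3$ there is a self-correcting family of commuting projector Hamiltonians, local in $\mathbb R^3$, whose ground space encodes exactly $r$ qubits. The logical gate $C^{r-1}Z$ is implemented by a local circuit of constant depth that commutes with the Hamiltonian.*

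**Theorem 1.2.** *For every $r\ge3$ there is a self-correcting family of CSS stabilizer Hamiltonians, local in $\mathbb R^{r+1}$, consisting of $r$ blocks with one logical qubit each. The logical gate $C^{r-1}Z$ is implemented by a local circuit of constant depth made of physical $C^{r-1}Z$ gates across the blocks.*

The circuit in Theorem 1.2 is transversal in the same sense as the CCZ gate of the six-dimensional toric code. Both theorems come from one construction, and the proof has four steps.

1. We glue many parallel sheets along walls of all length scales, and place the result in one more dimension with bounded density.
2. We put a gauge theory on the sheets, with wall conditions that respect the group law and a phase of degree $r$.
3. We show that every isolated cluster of excitations, Abelian or not, is created by operators supported near it.
4. We show that thermal excitations are sparse, because the equations of the theory become linear once suitable variables are fixed.

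The idea of doubling the cost of each kind of error on alternate scales, and of perturbing and rescaling to control the density, is due to [BDL26]. An explicit embedding by colouring appears in [Yua26], and our complex resembles a Laakso space [Laa00]. Gates from cup products and sheaves appear in [BDET24, Lin24], and networks of non-Abelian patches in [ZTKH26]. Boundary conditions that force products of logical bits are used in [WS26]. The decomposition of a sparse set into clusters is the method of Gács, as used in [DRS12, BH13]. As in [BDL26], the memory starts in a thermal encoded state. We do not treat the preparation of that state, or the completion of our gates to a universal set.

Section 2 reviews the thermal dynamics. Section 3 builds the complex, and Section 4 classifies the flat connections on it. Section 5 defines the Hamiltonians and the gate. Section 6 describes the excited spaces in terms of local operators, and Section 7 proves the theorems. Section 8 writes out the smallest three-dimensional model.

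## 2 Review of self-correction

Let $H$ be a sum of commuting local projectors on $N$ qubits, with Gibbs state $\rho=e^{-\beta H}/Z$. A *bath* consists of $O(N)$ Hermitian operators $O_\alpha$ of norm at most 1, each acting on $O(1)$ qubits, and rates $0\le\gamma_\alpha(\nu)\le1$ with $\gamma_\alpha(-\nu)=e^{-\beta\nu}\gamma_\alpha(\nu)$. Let $O_\alpha(\nu)$ be the component of $O_\alpha$ that lowers the energy by $\nu$. Since the terms of $H$ commute, only $O(1)$ frequencies $\nu$ occur, and each $O_\alpha(\nu)$ acts on $O(1)$ qubits. The Davies generator is

$$\mathcal L(\varrho)=-i[H,\varrho]+\sum_{\alpha,\nu}\gamma_\alpha(\nu)\Big(O_\alpha(\nu)\varrho\, O_\alpha(\nu)^\dagger-\tfrac12\{O_\alpha(\nu)^\dagger O_\alpha(\nu),\varrho\}\Big).$$

We use the definition of [BDL26], which follows [AHHH10, CLBT10].

**Definition 2.1.** A family of Hamiltonians with $N\to\infty$ is *self-correcting* if there are $\beta_0,\eta>0$ with the following property. For $\beta>\beta_0$ there are encoding and decoding channels with $\mathrm{Dec}\circ\mathrm{Enc}=\mathrm{id}$ such that, for every bath and all large $N$,

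$$\|e^{t\mathcal L}\mathrm{Enc}(\sigma)-\mathrm{Enc}(\sigma)\|_1\le t\,e^{-N^\eta}$$

for all logical states $\sigma$ and all $t\ge0$. A unitary $U$ *implements* the logical gate $\bar U$ if it acts as $\bar U$ on the ground space and $\mathrm{Dec}(U\varrho U^\dagger)=\bar U\,\mathrm{Dec}(\varrho)\bar U^\dagger$ for every state $\varrho$.

The following identity is standard.

**Lemma 2.2.** *If $M$ commutes with $H$, then $\mathcal L(M\rho)=\sum_\alpha\mathcal D_\alpha(M)\rho$, where*

$$\mathcal D_\alpha(M)=\sum_\nu\gamma_\alpha(\nu)\Big(O_\alpha(\nu)^\dagger M O_\alpha(\nu)-\tfrac12\{O_\alpha(\nu)^\dagger O_\alpha(\nu),M\}\Big).$$

*Proof.* We have $O_\alpha(\nu)^\dagger=O_\alpha(-\nu)$ and $\rho\,O_\alpha(\nu)^\dagger=e^{-\beta\nu}O_\alpha(\nu)^\dagger\rho$. Move $\rho$ to the right and replace $\nu$ by $-\nu$ in the first term. ∎

# Part II. Gauge theory on a hierarchy of sheets

## 3 The sheeted complex

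### 3.1 Walls and sheets

Fix integers $d\ge2$, $r\ge3$, $s\ge1$ and a large even integer $\lambda$. The letter $C$ denotes constants independent of the size parameter $n$ and of $\beta$. Put $\ell=2\lambda^n$ and give $Q=[0,s\ell]^d$ the unit cubical lattice. A *tile* is a $(d-1)$-cell of the coarse lattice $\ell\mathbb Z^d$ that lies in $\partial Q$.

For $1\le j\le n$, a *wall of level $j$* is a hyperplane on which one coordinate equals an odd multiple of $\lambda^j$. Its *type* is the residue of $j$ modulo $r+1$, taken in $\{0,\dots,r\}$. Walls of different levels are distinct. The walls of level $j$ cut $\mathbb R^d$ into open cubes centred at the points of $2\lambda^j\mathbb Z^d$, called *chambers of level $j$*. Since $\lambda$ is even:

$$\text{a tile or a wall of level}>j\text{ that meets a closed chamber of level }j\text{ contains its centre.}\tag{3.1}$$

Define

$$X=X_n=\big(Q\times\mathbb Z_3^n\big)/\!\sim,$$

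where $(p,c)\sim(p,c')$ if $c_j=c'_j$ for every $j$ such that $p$ lies on no wall of level $j$. So there are $3^n$ *sheets* $Q\times\{c\}$, and along a wall of level $j$ we glue the three sheets that differ only in the digit $c_j$. This is a cubical complex with a projection $\pi\colon X\to Q$.

We call its $d$-cells *cubes*, its $(d-1)$-cells *facets*, and its 2-cells *squares*. Write $\mathrm{St}(x)$ for the set of cubes containing a cell $x$. A point lies in at most $3^d$ sheets. A facet lies in six cubes if it is over a wall, in one if it is over $\partial Q$, and in two otherwise.

Distances are taken in the 1-skeleton of $X$, and $B(v,R)$ is the set of vertices within distance $R$ of $v$. For a set $D$ of vertices, $D^{+R}$ is its $R$-neighbourhood. Radii are integers.

### 3.2 Placing the complex in $\mathbb R^{d+1}$

**Proposition 3.1.** *Let $M=(d+1)3^{d+1}$. If $\lambda$ is large enough in terms of $d$, then for every $n$ there is a continuous function $h\colon X_n\to\mathbb R$ with two properties.*

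1. *It is 1-Lipschitz on each sheet for the sup norm.*
2. *For each $p\in Q$ and each interval $I$ of length 1, at most $M$ labels $c$ satisfy $h(p,c)\in I$.*

*Proof.* For $n=0$ take $h=0$. Suppose $h$ is given on $X_n$. We first perturb it to separate the sheets.

Say that two distinct vertices *conflict* if their projections are within sup distance 2 and their heights differ by at most 10. Each vertex conflicts with fewer than $k=20\cdot5^dM$ others. Choose colours $\chi(v)\in\{0,\dots,k-1\}$ that differ on conflicting vertices, and put

$$y_v=\lfloor h(v)\rfloor+\frac{\chi(v)}k,\qquad \epsilon=\frac1{4k},\qquad t_v=\frac12+\chi(v)\epsilon .$$

For a point $x$ in a cube with vertex $v$, let $u_v(x)$ be the number $(|\pi(x)-\pi(v)|_\infty-t_v)/\epsilon$ truncated to $[0,1]$. Define

$$h'(x)=\max_v\,\big(y_v-10\,u_v(x)\big),$$

where $v$ runs over the vertices of a cube containing $x$.

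All these vertices satisfy $|y_v-h(x)|\le2$, and one of them has $u_v(x)=0$. So $|h'-h|\le2$, and a maximizing vertex has $u_v(x)<1$. Such a vertex is at sup distance less than 1 from $x$, so it belongs to the smallest cell containing $x$. Hence $h'$ is well defined and continuous. It is $40k$-Lipschitz on each sheet.

Fix $p$ and an interval $I$ of length $1/(2k)$. For each $c$ with $h'(p,c)\in I$, choose a maximizing vertex in that sheet. Any two distinct chosen vertices conflict, so their colours differ. We count them.

- If $u_v=0$, then $y_v\in I$. This determines the colour, so there is at most one such vertex.
- If $0<u_v<1$, then $|p_i-\pi(v)_i|\in(t_v,t_v+\epsilon)\subset(\frac12,1)$ for some $i$. This number equals $1-\mathrm{dist}(p_i,\mathbb Z)$, so $i$ determines the colour. There are at most $d$ such vertices.

Each vertex lies in at most $3^d$ sheets, so at most $M/3$ labels satisfy $h'(p,c)\in I$. On $X_{n+1}$ take the function

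$$(p,c_1,\dots,c_{n+1})\longmapsto 2k\,h'(p/\lambda,c_2,\dots,c_{n+1}).$$

It respects the gluing and satisfies (2). It satisfies (1) when $\lambda\ge80k^2$. ∎

We fix such a $\lambda$. The map $(\pi,h)\colon X\to\mathbb R^{d+1}$ sends adjacent vertices to points at bounded distance and puts $O(1)$ vertices in each unit ball. In particular,

$$|B(v,R)|\le CR^{d+1}\qquad(R\ge1).\tag{3.2}$$

### 3.3 Boxes and twins

For $1\le j\le n$ and $z\in Q\cap2\lambda^j\mathbb Z^d$, consider the rectangle

$$Q_{j,z}=Q\cap\big(z+[-2\lambda^j+1,\,2\lambda^j-1]^d\big).$$

A *$j$-box* is a connected component of $\pi^{-1}(Q_{j,z})$. No side of the rectangle lies on a wall.

Every ball of radius less than $\lambda^j$ lies in a $j$-box. Also, a $j$-box has diameter at most $C\lambda^j$. Indeed, a digit of level $i\le j$ can be changed by a round trip of length $2\lambda^i$ to the nearest wall of that level, and at most $d$ higher digits vary in the box.

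Let $\tau_j$ be the automorphism of $X$ that adds 1 to the digit $c_j$. It fixes the points over walls of level $j$.

**Lemma 3.2.** *Let $i$ be a type, $v$ a vertex, and $1\le R\le\lambda^n/C$. There are a level $j$ of type $i$ and a connected component $Y$ of the preimage of a chamber of level $j$ such that:*

- *$B(v,R)\subset Y$;*
- *$Y$ and $\tau_jY$ are disjoint;*
- *the vertices of their closures lie in $B(v,CR)$.*

We call $(Y,\tau_jY)$ a *twin pair of type $i$* for the ball.

*Proof.* Let $j_0$ be minimal with $\lambda^{j_0}>2R$. At most $d$ walls of level at least $j_0$ meet $\pi(v)+[-R,R]^d$. So among the first $d+1$ levels of type $i$ from $j_0$ on, there is a level $j$ whose walls miss this set. Then $\lambda^j\le CR$, and the ball projects into one chamber of level $j$. Let $Y$ be the component containing $v$. The digit $c_j$ is constant on $Y$, so $\tau_jY\ne Y$. Both closures lie in one $j$-box. ∎

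The set $Y$ is open. So every cell that contains a cell of $Y$ belongs to $Y$.

## 4 Flat connections on the sheeted complex

### 4.1 The gauge groups

We treat two models together. In each, the gauge group is $G=1+J$, where $J$ is a nilpotent $\mathbb F_2$-algebra with basis $E_e$. The indices $e$, called *coordinates*, are nonempty subsets of $[r]=\{1,\dots,r\}$. Each coordinate has a union of tiles $\partial_eQ$, on which it will vanish.

**Model A (for Theorem 1.1).** Take $d=2$. The coordinates are the intervals $e=\{i,\dots,j\}\ne[r]$, and $E_e$ is the matrix unit in row $i$ and column $j+1$. We work modulo the corner $E_{[r]}$. Thus $G$ is the quotient of the group $\tilde G$ of unitriangular $(r+1)\times(r+1)$ matrices by its centre.

Going around $\partial Q$, label consecutive tiles by

$$\{1\},\{2\},\{1\},\{2\};\quad \{3\},[2],\{3\};\quad\{4\},[3],\{4\};\quad\dots;\quad\{r\},[r-1],\{r\}.$$

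Then label one further tile by each coordinate not yet used, and leave any other tiles blank. We choose $s$ so that there are enough tiles. Let $\partial_eQ$ be the union of the tiles not labelled $e$.

**Model B (for Theorem 1.2).** Take $d=r$ and $s=1$. The coordinates are the singletons and all products in $J$ vanish, so $G=\mathbb Z_2^r$. Let $\partial_{\{i\}}Q$ consist of the two sides $p_i=0$ and $p_i=\ell$.

In both models, a nonzero product $E_eE_{e'}$ equals $E_{e\sqcup e'}$ with $e$ and $e'$ disjoint. The set $\partial_eQ$ has two components if $|e|=1$ and is connected otherwise.

### 4.2 Connections and gauge transformations

Let $\xi$ be a facet. A function $\varphi\colon\mathrm{St}(\xi)\to\mathbb F_2$ is *admissible for $e$* if:

- its values sum to zero, when $\xi$ is over a wall whose type belongs to $e$;
- it is zero, when $\xi$ is over $\partial_eQ$;
- it is constant, in all other cases.

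A wall is *Neumann* for $e$ if its type belongs to $e$, and *Dirichlet* otherwise. Walls of type 0 are Dirichlet for every coordinate.

For any cell $x$, let $F_e(x)$ be the space of functions $\mathrm{St}(x)\to\mathbb F_2$ that are admissible for $e$ at every facet containing $x$. If $x\subset x'$, restriction gives a map $F_e(x)\to F_e(x')$. Summing restrictions defines the differential $\delta$ of a cochain complex $C^\bullet(X;F_e)$.

**Lemma 4.1.**

1. *If $E_eE_{e'}\ne0$, then $F_e(x)F_{e'}(x)\subset F_{e\sqcup e'}(x)$ under pointwise multiplication.*
2. *If the coordinates $e_1,\dots,e_k$ partition $[r]$, $\xi$ is a facet, and $\varphi_i\in F_{e_i}(\xi)$, then the values of $\varphi_1\cdots\varphi_k$ sum to zero.*

*Proof.* It suffices to look at one facet. At an interior facet, disjointness implies that at most one factor is Neumann, and the others are constant. This proves (1) there. It also proves (2), since a constant function on two or six cubes has sum zero.

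At a boundary facet of Model A, all coordinates but at most one vanish, and there are at least two factors. At a boundary facet of Model B, one of the $r$ coordinates vanishes, and (1) is vacuous. ∎

By (1),

$$\Gamma(x)=\Big\{1+\sum_e\varphi_eE_e:\varphi_e\in F_e(x)\Big\}$$

is a subgroup of $G^{\mathrm{St}(x)}$ of bounded order.

Orient the edges in the positive coordinate directions. A *connection* $a$ assigns $a_y\in\Gamma(y)$ to every edge $y$. Its coordinates are cochains $a_e\in C^1(X;F_e)$. It is *flat* on a square $f$ if the product of the $a_y^{\pm1}$ around $f$, restricted to $\mathrm{St}(f)$, is 1.

A *gauge transformation* assigns $g_v\in\Gamma(v)$ to every vertex. On an edge $y$ from $v$ to $w$ it acts by $(g\cdot a)_y=g_va_yg_w^{-1}$, with the factors restricted to $\mathrm{St}(y)$. Gauge transformations preserve flatness on each square.

### 4.3 Gauge classes

**Lemma 4.2.** *For every box $K$ we have $H^1(K;F_e)=0$. Summation over the sheets induces an isomorphism $H^1(X;F_e)\cong H^1(Q,\partial_eQ;\mathbb F_2)$.*

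*Proof.* Let $K$ be a $j$-box, or let $K=X$ and $j=n$. Let $\Lambda$ be the set of levels of the walls meeting $\pi(K)$. The sheets of $K$ are indexed by $\mathbb Z_3^\Lambda$. Cubes outside a box contribute no additional data, since the sides of its rectangle are not walls.

The functions on $\mathbb Z_3$ form the direct sum of the constants and the space $V_0$ of functions with sum zero. Decompose in this way in each digit. The summands are indexed by the set $\Sigma\subset\Lambda$ of digits in which we choose $V_0$. On the summand $\Sigma$, admissibility says the following.

- The values on the two sides of an interior facet agree, unless the facet is on a wall whose level is in $\Sigma$.
- On such a wall, both values vanish if the wall is Dirichlet, and both are free if it is Neumann.
- The value vanishes on $\partial_eQ$.

Cut $\pi(K)$ along the walls with levels in $\Sigma$ into closed rectangles $\Delta$. Let $\Delta_D$ be the union of the facets of $\Delta$ that lie on these Dirichlet walls or in $\partial_eQ$. We obtain

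$$C^\bullet(K;F_e)\cong\bigoplus_\Sigma V_0^{\otimes\Sigma}\otimes\bigoplus_\Delta C^\bullet(\Delta,\Delta_D;\mathbb F_2).$$

Since $\Delta$ is contractible, $H^1(\Delta,\Delta_D)=0$ whenever $\Delta_D$ is empty or connected. We check this in two cases.

Suppose $\Sigma$ is nonempty with least element $i\le j$. Then $\Delta$ lies in a closed chamber of level $i$, with centre $u$. By (3.1) and the shape of $\pi(K)$, each interval factor of $\Delta$ has one end on a wall of level $i$. Its other end is also on such a wall, or is within distance 1 of the corresponding coordinate of $u$.

Again by (3.1), the part of $\Delta_D$ on tiles and higher walls is a union of rectangles. Each of them contains the point of $\Delta$ nearest to $u$ and reaches a side of level $i$. If level $i$ is Neumann, this part is all of $\Delta_D$. If it is Dirichlet, we add the sides of level $i$. Their union is connected, because there is one in each of the $d\ge2$ directions. So $\Delta_D$ is empty or connected.

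Suppose instead that $K$ is a box over $Q_{j,z}$ and $\Sigma$ has no element $\le j$. All relevant walls and tiles contain $z$, so $\Delta_D$ is empty or star-shaped about $z$.

Only the case $K=X$, $\Sigma=\emptyset$ remains. This summand is $C^\bullet(Q,\partial_eQ)$. The projection onto it is summation over the sheets, since $3^n$ is odd. ∎

Thus $H^1(X;F_e)$ is $\mathbb F_2$ for singletons and zero otherwise. For a flat connection $a$, each $a_{\{i\}}$ is a cocycle. Its class $b_i\in\mathbb F_2$ is gauge invariant, and we call $b=(b_1,\dots,b_r)$ the *label* of $a$.

The bit $b_i$ is the sum of $a_{\{i\}}$ over all sheets and along any path joining the two components of $\partial_{\{i\}}Q$. There are two such paths at distance at least $\ell$ from each other: the two tiles labelled $\{i\}$ in Model A, and two parallel edges of $Q$ in Model B. Therefore

$$\text{a cocycle in }C^1(X;F_{\{i\}})\text{ whose support has diameter less than }\ell\text{ is a coboundary.}\tag{4.1}$$

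**Proposition 4.3.** *Every flat connection on a box is gauge equivalent to the trivial one. Two flat connections on $X$ with the same label are gauge equivalent.*

*Proof.* Suppose two flat connections $a,a'$ agree in all coordinates of size less than $k$. The $e$-coordinate of the flatness equation is $\delta a_e$ plus a polynomial in smaller coordinates. So $a_e+a'_e$ is a cocycle for $|e|=k$. By Lemma 4.2, and by equality of the labels when $k=1$ on $X$, it equals some $\delta g_e$. The gauge transformation $1+\sum_{|e|=k}g_eE_e$ makes the connections agree in all coordinates of size at most $k$. Induct on $k$. ∎

### 4.4 A phase of degree $r$

For each cube $q$ we define $\omega_q(a)\in\mathbb F_2$ from the values of $a$ at $q$ on the edges of $q$.

- In Model A, lift each value to $\tilde G$ with corner entry zero. Let $\omega_q$ be the corner entry of the product around $q$, starting at the lowest vertex.
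- In Model B, let $\omega_q=(a_{\{1\}}\cup\dots\cup a_{\{r\}})(q)$. This cubical cup product is the sum of $\prod_i a_{\{i\}}(y_i)$ over the edge paths $(y_1,\dots,y_r)$ from the lowest to the highest vertex of $q$.

Put $\Omega(a)=\sum_q\omega_q(a)$.

**Proposition 4.4.**

1. *If $a$ is flat on all squares of the cubes containing $v$, then gauge transformations at $v$ do not change $\Omega(a)$.*
2. *Every $b\in\mathbb F_2^r$ is the label of a flat connection, and $\Omega=b_1\cdots b_r$ on such connections.*

*Proof.* (1) We show that $\omega_q$ changes by $\sum_{\xi\subset q}\theta_\xi(q)$, where each $\theta_\xi$ is a sum of products as in Lemma 4.1(2). The total change is then $\sum_\xi\sum_{q\in\mathrm{St}(\xi)}\theta_\xi(q)=0$.

In Model A the facets are edges. Lift the gauge transformation with corner entry zero, and let $\theta_y$ be the corner entry of $\tilde g_w\tilde a_y\tilde g_{w'}^{-1}$, for $y$ going from $w$ to $w'$. Expanding the matrix product shows that $\theta_y$ has the required form. It vanishes unless $v\in y$. On a flat square the lifted holonomy is central, so the lifted gauge transformation does not change it. Resetting the corner entries to zero changes it by $\sum_{y\subset q}\theta_y(q)$.

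In Model B, change one coordinate $a_{\{i\}}$ by $\delta g_{\{i\}}$. On every affected cube all coordinates are cocycles. By the Leibniz rule we may take $\theta=a_{\{1\}}\cup\dots\cup g_{\{i\}}\cup\dots\cup a_{\{r\}}$.

(2) By (1) and Proposition 4.3, it suffices to exhibit one connection for each $b$. We use the same connection on every sheet. This is admissible when $a_e$ vanishes on $\partial_eQ$. Since $3^n$ is odd, its label and its value of $\Omega$ can be computed on $Q$.

In Model B, put $a_{\{i\}}=b_i$ on the edges from $p_i=0$ to $p_i=1$, and zero elsewhere. Only the cube $[0,1]^r$ contributes to $\Omega$, and it gives $b_1\cdots b_r$.

In Model A, write $x_e(t)=1+tE_e\in\tilde G$. On one edge of each tile labelled $\{i\}$ put $x_{\{i\}}(b_i)$. On one edge of the tile labelled $[k]$, for $2\le k<r$, put $x_{[k]}(b_1\cdots b_k)$. Put 1 on all other boundary edges. Repeated use of

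$$\big(x_{[k-1]}(t)\,x_{\{k\}}(t')\big)^2=x_{[k]}(tt')$$

shows that the product around $\partial Q$ is $x_{[r]}(b_1\cdots b_r)$. This is trivial in $G$, so the boundary values extend to a flat connection on the disc $Q$. The lifted holonomies of its squares are central, so their product equals the lifted holonomy of $\partial Q$. Hence $\Omega=b_1\cdots b_r$. ∎

# Part III. The lattice model

## 5 The Hamiltonians and the logical gate

We follow Kitaev's construction [Kit03], with boundaries as in [BSW11]. On each edge $y$ put the Hilbert space $\mathbb C[\Gamma(y)]$. Choosing bases of the spaces $F_e(y)$ identifies it with a bounded number of qubits, which we place at the image in $\mathbb R^{d+1}$ of an endpoint of $y$. Connections form a basis of the total Hilbert space. Write $\mathcal A(D)$ for the algebra of operators on the edges with both ends in a vertex set $D$.

For each vertex $v$ we define three projectors.

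- $A_v$ averages over the gauge transformations at $v$.
- $B_v$ projects onto connections that are flat on all squares of the cubes containing $v$.
- $P_v=A_vB_v$, which lies in $\mathcal A(B(v,d))$.

They all commute. The Hamiltonian and the gate are

$$H=\sum_v(1-P_v),\qquad U|a\rangle=(-1)^{\Omega(a)}|a\rangle .$$

In Model B we also use the usual stabilizer Hamiltonian $H_{\mathrm{CSS}}$. It has one $X$-check for each basis vector of each $F_e(v)$, and one $Z$-check for each value of $\delta a_e$ on each square. Each violated check costs energy 1. Every $P_v$ is the product of the projectors of $O(1)$ nearby checks. Each check is implied by $P_w=1$, for any vertex $w$ of its cell. So $H_{\mathrm{CSS}}$ has the same ground space as $H$.

**Proposition 5.1.** *These Hamiltonians are local in $\mathbb R^{d+1}$. The ground space $\mathcal C$ has an orthonormal basis $|b\rangle$, $b\in\mathbb F_2^r$. The unitary $U$ is a local circuit of constant depth, commutes with every $P_v$, and acts on $\mathcal C$ as $\bar U=C^{r-1}Z$.*

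*Proof.* Locality follows from Proposition 3.1. Ground states are the gauge invariant functions on flat connections. By Propositions 4.3 and 4.4, a basis consists of the uniform superpositions $|b\rangle$ of the flat connections with label $b$. The gates $(-1)^{\omega_q}$ are diagonal and each edge meets boundedly many of them, so $U$ has constant depth. The remaining claims follow from Proposition 4.4. ∎

In Model B, $\omega_q$ is linear in each block, so $U$ is a product of physical $C^{r-1}Z$ gates.

Call a vertex set $D$ *small* if every connected component of the subgraph induced on $D^{+2}$ has diameter less than $\lambda^n$ in $X$.

**Lemma 5.2.** *If $D$ is small and $O\in\mathcal A(D)$, then the compression of $O$ to $\mathcal C$ is a scalar.*

*Proof.* Suppose two flat connections differ only on edges within $D$. Their difference in a singleton coordinate splits into cocycles, one for each component of $D^{+2}$. By (4.1) they have the same label. Hence $\langle b'|O|b\rangle=0$ for $b'\ne b$.

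Each component of $D^{+2}$ lies in a box. Applying Proposition 4.3 to each component separately, every label has a representative that is trivial within $D^{+2}$. A uniformly random connection $a$ with label $b$ is a uniformly random gauge transform of this representative. So the law of its restriction to $D^{+2}$ does not depend on $b$.

Now $\langle b|O|b\rangle$ is the expectation of $\sum_{a'}\langle a'|O|a\rangle$, where $a'$ runs over the flat connections that agree with $a$ outside $D$. This sum depends only on the restriction of $a$ to $D^{+2}$. ∎

## 6 Local operators and excitations

For a set $S$ of vertices, called a *syndrome*, let $\mathcal H_S$ be the space on which $P_v=0$ for $v\in S$ and $P_v=1$ for $v\notin S$. Let $\Pi_S$ be its projector.

### 6.1 Isolated clusters

The key property of the model is that an isolated cluster carries no topological charge.

**Proposition 6.1.** *There is an integer $\kappa\ge3d+2$, independent of $n$, with the following property. If $1\le R\le\lambda^n/\kappa$ and $S\cap B(v,2\kappa R)\subset B(v,R)$, then*

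$$\mathcal H_S\subset\operatorname{span}\ \mathcal A\big(B(v,\kappa R)\big)\,\mathcal H_{S\setminus B(v,R)} .$$

*Proof.* We use Lemma 3.2 a bounded number of times, and take $\kappa$ so large that all regions below lie in $B(v,\kappa R)$. Let $\mathcal F$ be the set of squares of the cubes that contain a vertex of $B(v,2\kappa R)$. Fix $\psi\in\mathcal H_S$.

*Step 1: removing flux.* Take a twin pair $(Y,\tau Y)$ of type 0 for $B(v,R+d)$. For a connection $a$ in the support of $\psi$, every non-flat square of $\mathcal F$ lies in $Y$. Define $a'$ by copying the values of $a$ from the edges of $\tau Y$ to the edges of $Y$, and changing nothing else.

The walls bounding $Y$ are Dirichlet for every coordinate, so the values of $a$ over these walls are invariant under $\tau$. Hence the holonomy of $a'$ on a square $f$ of $Y$ is that of $a$ on $\tau f$, which is trivial. Squares outside $Y$ have no edge in $Y$. So $a'$ is flat on $\mathcal F$.

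Let $\alpha$ run over the configurations on the edges of $Y\cup\tau Y$, and let $\alpha'$ be the result of copying. Then

$$\psi=\sum_\alpha|\alpha\rangle\langle\alpha'|\,\psi_\alpha,\qquad \psi_\alpha=|\alpha'\rangle\langle\alpha|\,\psi .$$

Choose a ball $V=B(v,R')$, with $R\le R'\le CR$, that contains the vertices of the closure of $Y\cup\tau Y$. Each $\psi_\alpha$ is flat on $\mathcal F$ and gauge invariant at all vertices of $B(v,2\kappa R)\setminus V$.

*Step 2: cutting off symmetries.* For each coordinate $e$, choose a type $i\in e$ and a twin pair $(Y_e,\tau_eY_e)$ of that type for $V$. Let $K$ be a box that contains all their closures and all edges meeting those closures.

We claim the following. *Let $a$ be a connection that is flat on $K$, and let $g$ be a gauge transformation on $K$ that fixes $a|_K$. Then some gauge transformation $g'$ supported in $K$ fixes all of $a$ and equals $g$ on $V$.*

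By Proposition 4.3 we may conjugate and assume that $a|_K$ is trivial. Then each coordinate $g_e$ is a 0-cocycle. Its value at a cube is the same at all vertices of that cube, so it defines a function $\varphi_e$ on the cubes of $K$. Set

$$\varphi'_e=\varphi_e\ \text{ on }Y_e,\qquad \varphi'_e=\varphi_e\circ\tau_e^{-1}\ \text{ on }\tau_eY_e,\qquad\varphi'_e=0\ \text{ elsewhere.}$$

This is admissible at the facets in $Y_e$ and $\tau_eY_e$. The walls bounding these sets are Neumann for $e$, and there the two equal contributions cancel. So $\varphi'_e$ is admissible everywhere, and $g'=1+\sum_e\varphi_e'E_e$ is a gauge transformation that fixes the trivial connection. It equals $g$ on $V$. All edges meeting its support lie in $K$, so it fixes $a$. This proves the claim.

*Step 3: removing charge.* Let $\mathcal G_{\rm in}$ and $\mathcal G_{\rm out}$ be the groups of gauge transformations supported on $V$ and on the other vertices of $K$. They commute. For a $\mathcal G_{\rm out}$-orbit $\mathcal O$ of flat connections on $K$, let $1_{\mathcal O}$ be the corresponding diagonal projector. Then $\psi_\alpha$ is the sum of the vectors $\phi=1_{\mathcal O}\psi_\alpha$. Each $\phi$ is flat on $\mathcal F$ and gauge invariant on $B(v,2\kappa R)\setminus V$.

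Let $g\in\mathcal G_{\rm in}$. If $g\mathcal O\ne\mathcal O$, then $1_{\mathcal O}\,g\phi=0$. If $g\mathcal O=\mathcal O$, we show that $g\phi=\phi$.

Take $a$ with $a|_K\in\mathcal O$. There is $g_1\in\mathcal G_{\rm out}$ such that $g_1^{-1}g$ fixes $a|_K$. By Step 2, some $g'$ supported in $K$ fixes $a$ and equals $g$ on $V$. Then $g\cdot a=gg'^{-1}\cdot a$, and $gg'^{-1}\in\mathcal G_{\rm out}$. So $\phi(g\cdot a)=\phi(a)$, as required.

Averaging over $g$ shows that $\phi$ is a positive multiple of $1_{\mathcal O}\big(\prod_{w\in V}A_w\big)\phi$.

We have now written $\psi=\sum_kO_k\psi_k$, where $O_k\in\mathcal A(B(v,\kappa R))$ and $P_w\psi_k=\psi_k$ for all $w\in B(v,2\kappa R)$. The remaining $P_w$ commute with every $O_k$. Projecting each $\psi_k$ onto the values that these $P_w$ take on $\psi$ finishes the proof. ∎

### 6.2 Sparse syndromes

Put $R_k=(100\kappa)^k$, and let $m$ be maximal with $R_m<\lambda^n$. For a vertex set $S$ define $S_0=S$ and

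$$S_{k+1}=\{v\in S_k:\ R_k<\mathrm{dist}(v,w)\le10\kappa R_k\text{ for some }w\in S_k\}.$$

Call $S$ *decodable* if $S_m=\emptyset$. In that case put

$$D(S)=\bigcup_{k<m}\ \bigcup_{v\in S_k}B(v,\kappa R_k).$$

If $S\subset T$, then $S_k\subset T_k$. So a subset $S$ of a decodable set $T$ is decodable, and $D(S)\subset D(T)$.

**Lemma 6.2.** *If $S$ is decodable, then $\mathcal H_S\subset\operatorname{span}\mathcal A(D(S))\,\mathcal C$, and $D(S)^{+3d}$ is small.*

*Proof.* Suppose the current syndrome is contained in $S_k$. At each $v\in S_k\setminus S_{k+1}$, Proposition 6.1 applies with $R=R_k$. It removes the part of the syndrome in $B(v,R_k)$ and adds nothing. After treating all such $v$, the syndrome is contained in $S_{k+1}$. Iterating gives the first claim.

For the second, call $B(v,2\kappa R_k)$ a *$k$-ball* if $v\in S_k\setminus S_{k+1}$. These balls cover $D(S)^{+\kappa}$. We show by induction that a path covered by balls of index less than $k$ has diameter at most $R_k$. The case $k=0$ is vacuous.

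Take a path covered by balls of index at most $k$, and suppose it visits a $k$-ball. Let $v$ be the centre of the first one. By induction, the centres of consecutively visited $k$-balls are at distance at most $5\kappa R_k$. If one centre is within $R_k$ of $v$, the next is within $6\kappa R_k$ of $v$. It is then within $R_k$ of $v$, because $v\notin S_{k+1}$. So the whole path stays within $(2\kappa+3)R_k$ of $v$, and its diameter is at most $R_{k+1}$.

Thus the components of $D(S)^{+\kappa}$ have diameter at most $R_m<\lambda^n$. Since $\kappa\ge3d+2$, the second claim follows. ∎

**Proposition 6.3.** *For decodable $S$ there are unitary identifications $\mathcal H_S\cong\mathcal C\otimes\mathcal K_S$ with the following properties.*

1. *If $T$ is decodable, $S,S'\subset T$ and $O\in\mathcal A(D(T))$, then $\Pi_{S'}O\Pi_S$ has the form $\mathrm{id}\otimes O'$.*
2. *On $\mathcal H_S$ we have $U=\bar U\otimes U_S$.*

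*Proof.* Let $S,S'\subset T$ with $T$ decodable. Let $O,O_1,O_2\in\mathcal A(D(T)^{+d})$ and $\phi_1,\phi_2\in\mathcal C$. For $w\notin D(T)^{+2d}$, the projector $P_w$ fixes $O_1\phi_1$. So on this vector $\Pi_S$ acts as a fixed element of $\mathcal A(D(T)^{+3d})$, and likewise for $\Pi_{S'}$ on $O_2\phi_2$. Lemmas 5.2 and 6.2 give

$$\langle\Pi_{S'}O_2\phi_2,\ O\,\Pi_SO_1\phi_1\rangle=c\,\langle\phi_2,\phi_1\rangle,\tag{6.1}$$

where $c$ does not depend on $\phi_1,\phi_2$.

Taking $S=S'=T$ and $O=1$, the constant $c$ defines a positive semidefinite form on $\mathcal A(D(S))$. Let $\mathcal K_S$ be the quotient by its null space. The map $\phi\otimes O_1\mapsto\Pi_SO_1\phi$ is an isometry, and it is onto $\mathcal H_S$ by Lemma 6.2. Now (6.1) gives (1).

For (2), note that

$$U\Pi_SO_1\phi=\Pi_S(UO_1U^\dagger)\bar U\phi,\qquad UO_1U^\dagger\in\mathcal A(D(S)^{+d}),$$

and apply (6.1) again. ∎

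## 7 Thermal stability

In this section the Hamiltonian is $H$ in Model A, and either $H$ or $H_{\rm CSS}$ in Model B. Its Gibbs state $\rho$ commutes with every $\Pi_S$. Give $S$ the probability $\operatorname{tr}(\Pi_S\rho)$.

### 7.1 Thermal excitations are sparse

**Lemma 7.1.** *There is $p(\beta)$, independent of $n$ and tending to 0 as $\beta\to\infty$, such that $\Pr[W\subset S]\le p(\beta)^{|W|}$ for every vertex set $W$.*

*Proof.* First consider $H$. Write $P_T=\prod_{w\in T}P_w$. We claim that

$$\operatorname{tr}(P_vP_T)\ge C^{-1}\operatorname{tr}(P_T)\tag{7.1}$$

for all $v$ and $T$. We may assume $v\notin T$.

Up to the factor $\prod_{w\in T}|\Gamma(w)|^{-1}$, the trace of $P_T$ counts pairs $(g,a)$. Here $g$ is a gauge transformation supported on $T$ that fixes $a$, and $a$ satisfies the flatness conditions of $B_w$ for $w\in T$. Each condition says that a word in the values of $g$ and $a$ equals 1.

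Fix $i\in[r]$, and call a variable an *$i$-variable* if its coordinate contains $i$. Each monomial in the $e$-coordinate of a word is a product of variables whose coordinates partition $e$. So that coordinate of the word contains no $i$-variable if $i\notin e$, and it is homogeneous linear in the $i$-variables if $i\in e$. Consequently, once all other variables are fixed, the solutions in the $i$-variables form a vector space or the empty set.

Impose the conditions of $B_v$ in $r$ steps, using at step $i$ their coordinates that contain $i$. The description just given holds at every step, including for the equations already added. Each step adds $O(1)$ homogeneous linear equations in the $i$-variables, so it retains at least a constant fraction of the solutions. Finally, inserting $A_v$ divides the normalization by $|\Gamma(v)|$ and keeps all solutions with $g_v=1$. This proves (7.1).

Put $x=e^{-\beta}$ and $M_W=\prod_{v\notin W}\big(x+(1-x)P_v\big)$. This is a nonnegative combination of the $P_T$. So (7.1) gives

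$$Z\ge\operatorname{tr}(P_WM_W)\ge C^{-|W|}\operatorname{tr}M_W .$$

On the other hand, $Z\Pr[W\subset S]\le x^{|W|}\operatorname{tr}M_W$. Thus we may take $p=Ce^{-\beta}$.

For $H_{\rm CSS}$, the analogue of (7.1) for individual checks holds with $C=2$. So any $k$ given checks are all violated with probability at most $(2e^{-\beta})^k$. If $W\subset S$, we can choose a violated check near each vertex of $W$. There are at most $C^{|W|}$ choices, and each contains at least $|W|/C$ distinct checks. The claim follows for large $\beta$ by a union bound, and for other $\beta$ we take $p=1$. ∎

Fix a constant $k_1$. Call $S$ *safe* if $S\cup D$ is decodable for every set $D$ of at most $k_1$ vertices.

**Lemma 7.2.** *There are $\beta_0,\eta>0$, independent of $k_1$, such that for $\beta>\beta_0$ and large $n$,*

$$\Pr[S\text{ is not safe}]\le e^{-2N^\eta}.$$

*Proof.* Unwinding the definition of $S_k$, membership $v\in S_k$ is certified by a binary tree of depth $k$ with leaves in $S$. Its two subtrees certify $v,w\in S_{k-1}$, where $R_{k-1}<\mathrm{dist}(v,w)\le10\kappa R_{k-1}$. The leaves of a depth-$k$ tree lie within $\sum_{i<k}10\kappa R_i<R_k/2$ of its root. By induction, its $2^k$ leaves are distinct.

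Let $n_k$ be the maximal number of possible depth-$k$ trees at a given root. By (3.2),

$$n_{k+1}\le C(10\kappa R_k)^{d+1}n_k^2 .$$

Since $\sum_k2^{-k}\log R_k$ converges, $n_k\le C_1^{2^k}$ for some constant $C_1$. Choose $\beta_0$ so that $C_1p(\beta)\le\frac12$ for $\beta>\beta_0$. Lemma 7.1 then gives

$$\Pr[S_k\ne\emptyset]\le CN\,2^{-2^k}.$$

Choose $k_0$ with $2^{k_0}>k_1$. If $S$ is not safe, some $S\cup D$ contains the leaves of a depth-$m$ tree. One of its $2^{k_0}$ subtrees of depth $m-k_0$ has no leaf in $D$. So $S_{m-k_0}\ne\emptyset$. Finally, $m$ grows linearly in $n$ and $N\le C(3\lambda^d)^n$. Hence $2^m\ge N^{2\eta}$ for some $\eta>0$ and all large $n$, and the bound follows. ∎

### 7.2 Proof of Theorems 1.1 and 1.2

By Proposition 5.1, it remains to construct the channels of Definition 2.1.

For a state $\sigma$ on $\mathcal C$, let $\hat\sigma$ act as $\sigma\otimes\mathrm{id}$ on each decodable $\mathcal H_S$, and as zero on the other $\mathcal H_S$. It clearly commutes with $H$.

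It also commutes with $H_{\rm CSS}$. To see this, take a check and a vertex $w$ of its cell, and let $S$ be decodable. If $w\notin S$, the check is the identity on $\mathcal H_S$. If $w\in S$, it belongs to $\mathcal A(D(S))$, and Proposition 6.3(1) applies.

So in either case $\rho$ has the form $\mathrm{id}\otimes\rho_S$ on each decodable $\mathcal H_S$. Define

$$\mathrm{Enc}(\sigma)=\hat\sigma\rho/z,\qquad z=2^{-r}\Pr[S\text{ is decodable}].$$

The channel $\mathrm{Dec}$ measures $S$ and traces out $\mathcal K_S$. If $S$ is not decodable, it returns the maximally mixed state. Then $\mathrm{Dec}\circ\mathrm{Enc}=\mathrm{id}$. By Proposition 6.3(2), $U$ implements $\bar U$.

Now fix a bath. For each $\alpha$ there is a vertex set $D_\alpha$ of bounded size such that every $O_\alpha(\nu)$ lies in $\mathcal A(D_\alpha)$. Choose $k_1$ to bound the sizes of the sets $D_\alpha^{+d}$.

If $S$ is safe, then $T=S\cup D_\alpha^{+d}$ is decodable. The operators $O_\alpha(\nu)$ commute with $P_w$ for $w\notin T$, so they preserve $\bigoplus_{S'\subset T}\mathcal H_{S'}$. By Proposition 6.3(1), they commute with $\hat\sigma$ on this space. Hence $\mathcal D_\alpha(\hat\sigma)$ vanishes on $\mathcal H_S$.

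Since $\|\mathcal D_\alpha(\hat\sigma)\|=O(1)$, Lemmas 2.2 and 7.2 give

$$\|\mathcal L\,\mathrm{Enc}(\sigma)\|_1\le O(N)\,z^{-1}\Pr[S\text{ is not safe}]\le e^{-N^\eta}$$

for large $N$. The channel $e^{t\mathcal L}$ contracts the trace norm. Integrating over time gives the bound in Definition 2.1.

Model A with $H$ proves Theorem 1.1. Model B with $H_{\rm CSS}$ proves Theorem 1.2. ∎

**Remark 7.3.** For the Hamiltonian $H$, the gate commutes with $\rho$, so

$$U\,\mathrm{Enc}(\sigma)\,U^\dagger=\mathrm{Enc}(\bar U\sigma\bar U^\dagger).$$

The gate therefore returns the memory to a thermal encoded state. It can be applied at any times during storage without weakening the bound of Definition 2.1.

## 8 Example: the CCZ gate in three dimensions

Take Model A with $r=3$. The group $G$ has order 32, and its coordinates are $1,2,3,12,23$. We may take $s=2$, with the eight tiles labelled

$$1,\ 2,\ 1,\ 2,\ 3,\ 12,\ 3,\ 23 .$$

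On each sheet, flatness reads

$$\delta a_1=\delta a_2=\delta a_3=0,\qquad\delta a_{12}=a_1\cup a_2,\qquad\delta a_{23}=a_2\cup a_3 .$$

The Neumann coordinates on the four types of wall are as follows. All other coordinates are Dirichlet.

| Type | Neumann coordinates |
|---|---|
| 0 | none |
| 1 | $a_1,\ a_{12}$ |
| 2 | $a_2,\ a_{12},\ a_{23}$ |
| 3 | $a_3,\ a_{23}$ |

On flat connections the gate is

$$U=(-1)^{\sum_{\text{sheets}}\int(a_1\cup a_{23}+a_{12}\cup a_3)} .$$

The integrand represents the Massey triple product of $a_1,a_2,a_3$, in accordance with Dwyer's description of Massey products by unitriangular matrices [Dwy75]. It has degree three in the logical bits but is a 2-cochain. This is why two-dimensional sheets suffice, and the memory fits in $\mathbb R^3$. The abelian model uses the 3-cochain $a_1\cup a_2\cup a_3$ instead, and fits in $\mathbb R^4$.
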